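\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\G}{\mathcal G}\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}\newcommand{\LL}{\mathbf L}
\newcommand{\vv}{\mathbf v}\newcommand{\dd}{\mathbf d}
\newcommand{\al}{\alpha}\newcommand{\be}{\beta}\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\kappa}\newcommand{\ze}{\zeta}\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}\newcommand{\ges}{\gtrsim}\newcommand{\ind}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
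\newcommand{\op}{\mathrm{op}}\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title[3-$d$ cubic SNLW with white and rougher noise]{Three-dimensional stochastic cubic nonlinear wave equation with space-time white noise and beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local well-posedness of the renormalized cubic wave equation on $\T^3$ forced by $\jb{\nabla}^{-\al}\xi$, where $\xi$ is a space-time white noise and $-\frac1{30}<\al\le0$. The known range was $\al>0$. For $\al<0$ the solutions are rougher than samples of the $\Phi^4_3$-measure. We control Picard iterates of all orders by the Gaussian Poincar\'e inequality and a single estimate for the linearized equation. We also show that the second Picard iterate diverges for $\al\le-\frac16$, before the probabilistic scaling threshold $-\frac14$ is reached.
\end{abstract}

\maketitle
\tableofcontents

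\section{Introduction}

\subsection{Stochastic wave equation with rough noise}
We consider the cubic stochastic nonlinear wave equation (SNLW) on $\T^3=(\R/2\pi\Z)^3$:
\begin{equation}\label{SNLW}
\dt^2u+(1-\Delta)u+u^3=\jb{\nabla}^{-\al}\xi,\qquad (u,\dt u)|_{t=0}=(u_0,u_1).
\end{equation}
Here $\xi$ is a space-time white noise. The stochastic convolution $\Psi$, which solves the linear equation with zero data, has spatial regularity $\al-\frac12-$. For $\al\le\frac12$ the cube must therefore be renormalized. With $\pi_N$ the projection onto spatial frequencies $|n|\le N$, one studies
\begin{equation}\label{SNLWN}
\dt^2u_N+(1-\Delta)u_N+u_N^3-3\sigma_N(t)u_N=\jb{\nabla}^{-\al}\pi_N\xi,\qquad (u_N,\dt u_N)|_{t=0}=(u_0,u_1).
\end{equation}
Oh, Wang, and Zine \cite[Theorem 1.1]{OWZ} proved that $u_N$ converges locally in time when $\al>0$ and the data lie in $H^s\times H^{s-1}$, $s>\frac12$. Our main result covers the white noise and a range of rougher noises.

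\begin{theorem}\label{THM}
Let $-\frac1{30}<\al\le0$ and $s>\frac12-2\al$. There exist $T_0,\theta>0$ and deterministic functions $\sigma_N\in C([0,T_0])$, depending only on $\al$ and $s$, with the following property.

Let $(u_0,u_1)\in H^s(\T^3)\times H^{s-1}(\T^3)$. For each $0<T\le T_0$ there is an event $\Omega_T$, determined by the noise on $[0,T]$, with $\mathbb P(\Omega_T)\ge1-C(u_0,u_1)T^\theta$, on which
\begin{itemize}
\item[(i)] for every $N$, \eqref{SNLWN} has a unique solution $u_N\in L^4([0,T]\times\T^3)$;
\item[(ii)] $u_N$ converges to a limit $u$ in $C([0,T];H^{\al-\frac12-\delta}(\T^3))$ for every $\delta>0$;
\item[(iii)] $u-\Psi\in C([0,T];H^{-\frac16}(\T^3))$.
\end{itemize}
In particular, $u_N$ converges almost surely on a random time interval of positive length.
\end{theorem}

The counterterm is defined in \eqref{sigma}. It is the variance of a Picard iterate, corrected by a second term as in the parabolic $\Phi^4_3$-model. The limit is described by the nonlinear fixed point problem \eqref{Phi}.

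Let us compare this with earlier work. The argument of Oh, Pocovnicu, and Tzvetkov \cite{OPT} gives $\al>\frac14$. Gubinelli, Koch, and Oh \cite{GKO} brought the paracontrolled calculus of \cite{GIP} to wave equations, and Bringmann \cite{Bring} developed it for a Hartree nonlinearity with arbitrarily small smoothing. The range $\al>0$ in \cite{OWZ} rests on his estimates, and $\al=0$ is left open there.

The closest result is due to Bringmann, Deng, Nahmod, and Yue \cite{BDNY}. They solved the \emph{unforced} cubic equation with data drawn from the Gibbs measure or the Gaussian free field. These data have regularity $-\frac12-$, which corresponds to $\al=0$. We know of no earlier result below this regularity, for either the forced or the unforced equation. For recent work on the forced equation with stronger dispersion, see \cite{Liu}. Unlike \cite{BDNY}, we do not treat random data or global dynamics.

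The probabilistic scaling \cite{DNY2,BDNY} suggests local well-posedness for all $\al>-\frac14$. Expansions around $\Psi$ break down before that point.

\begin{proposition}\label{PROP:var}
Let $\al\le-\frac16$, $0<T\le1$, and $\Psi_N=\pi_N\Psi$. Let $\sigma_N\in C([0,T])$ be any deterministic functions. Then the laws of $\Psi_N^3-3\sigma_N\Psi_N$, and hence of its Duhamel integral, are not tight in $\mathcal D'((0,T)\times\T^3)$.
\end{proposition}

This elementary fact is a variance blowup of the kind found in \cite{OO}. That high-to-low interactions may raise the threshold for wave equations is pointed out in \cite{BDNY,DNY2}.

\begin{remark}
We do not determine the optimal threshold. The range $-\frac16<\al\le-\frac1{30}$ remains open, and $\frac1{30}$ is an artifact of our estimates. Proposition \ref{PROP:var} is ill-posedness in the mild sense of \cite{OT}; it does not assert that $u_N$ diverges.
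\end{remark}

\begin{remark}
Theorem \ref{THM} also holds with a damping term $\dt u$, as in the canonical stochastic quantization equation discussed in \cite[Remark 1.6]{OWZ}. Since $\dt^2+\dt+1=(\dt+\frac12)^2+\frac34$, one replaces $\chi(t)$ below by $e^{-t/2}\chi(t)$ and the mass $1$ by $\frac34$. No estimate changes.
\end{remark}

\subsection{Outline of the proof}
Fix $\be>-\al$. Let $\G$ be the Duhamel operator of the massless equation, $z$ its stochastic convolution, and $\Theta=z^2-\E z^2$. The map $v\mapsto\G(\Theta v)$ needs input of regularity $\frac12+2\be$ and returns output of regularity $\frac12-2\be$. As in \cite{GKO,Bring,BDNY}, we close this gap with a paracontrolled ansatz
\[
v=v^\sharp+\G(Za+Wb).
\]
Here $Z$ and $W$ are paraproducts with $z$ and $\Theta$. The term $Za$ also absorbs the low frequencies of $zv$, an interaction that is isolated in \cite{BDNY} as well. The proof has four steps.

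\smallskip
(1) We bound the linearization around $U=z+w$, assuming only three bounds on $w$ and $U^2$. This requires a second renormalization. A naive estimate suggests a divergence along the whole light cone, which no local counterterm could remove. It does not occur, because the singular part of the covariance of $z$ is odd across the cone. This is a physical-space form of the sine cancellation in \cite{GKO,Bring,BDNY}.

(2) The Malliavin derivative of a Picard iterate is given by the linearized iteration. The Poincar\'e inequality and Step (1) then give the three bounds for every iterate, by induction. We borrow the use of the Poincar\'e inequality in place of diagrams from the parabolic theory \cite{LOTT,HS}. The dispersive gain is carried here by Schatten norms.

(3) The linearized operator is slightly smoothing. By interpolation, the error of a high Picard iterate grows like an arbitrarily small power of $N$.

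(4) All objects are polynomials in the Fourier multiplier of the noise. Since $\be>-\al$, this turns the small growth into convergence. A fixed point argument removes the error.

\smallskip
Section \ref{SEC:2} sets up the tools. Section \ref{SEC:3} states the stochastic estimates and derives Theorem \ref{THM} from them. Section \ref{SEC:4} proves these estimates and Proposition \ref{PROP:var}. The appendices contain the counting estimate and the analysis on the light cone.

\section{Notations and basic lemmas}\label{SEC:2}

We fix $0<\be<\frac1{30}$ and put
\[
r=\tfrac3{20},\qquad \eta=\tfrac16,\qquad q=\tfrac{17}{60},\qquad\ell(K)=K^{3/4}.
\]
The number $\eps>0$ is sufficiently small in terms of $\be$ and of the exponent $\kk>2\be$ in Section \ref{SEC:3}.

We write $x\prec y$ if $x\le\mathcal C K_{\max}^{C\eps}y$. Here $C$ is an absolute constant and $K_{\max}$ is the largest frequency in the estimate ($K_{\max}=1$ if there is none). The factor $\mathcal C$ is a random variable, independent of the frequencies and of the functions involved. Its moments are bounded uniformly over the admissible noises of Definition \ref{DEF:adm}. By dyadic summation, it suffices to check moment bounds for each choice of frequencies. All dyadic sums below have a power to spare, which absorbs $K_{\max}^{C\eps}$.

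We write $\|\cdot\|_\op$, $\|\cdot\|_\HS$, and $\|\cdot\|_{S_4}$ for the operator, Hilbert--Schmidt, and Schatten $4$-norms. Recall that
\begin{equation}\label{S4}
\|O\|_{S_4}^2\le\|O\|_\op\|O\|_\HS,\qquad\|OO'\|_\HS\le\|O\|_{S_4}\|O'\|_{S_4}.
\end{equation}
Functions are identified with multiplication operators. The symbol $O^*$ denotes the transpose for the pairing $\int ff'$.

\subsection{Fourier restriction norms}
It is convenient to make time periodic. We work on $\T^4=\T_t\times\T^3_x$, with frequencies $\ze=(\tau,n)\in\Z^4$. Fix $T_0\le\frac14$ and $\chi\in C_c^\infty((-2T_0,2T_0))$ with $\chi=1$ on $[-T_0,T_0]$. Implicit constants may depend on $\chi$; exponents do not. Set
\begin{equation}\label{G}
\G f(t)=\int_0^\infty\chi(\rho)\frac{\sin(\rho|\nabla|)}{|\nabla|}f(t-\rho)\,d\rho
=\int_0^\infty\chi(\rho)\rho\int_{S^2}f(t-\rho,\cdot-\rho\omega)\,d\omega\,d\rho,
\end{equation}
where $d\omega$ is normalized. The modulation of $\ze$ is $\mu(\ze)=\jb{|\tau|-|n|}$. Define
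\[
g(\ze)=\jb n^{-1}\mu(\ze)^{-1-\eps},\qquad
\|v\|_{X^\sigma}=\|\jb n^\sigma g^{-\frac12}\widehat v\|_{\ell^2},\qquad
\|f\|_{Y^\sigma}=\|\jb n^\sigma g^{\frac12}\widehat f\|_{\ell^2}.
\]
Thus $X=X^0$ is the usual space $X^{\frac12,\frac{1+\eps}2}$, and $Y=Y^0$ is its dual. Integration by parts in \eqref{G} gives
\begin{equation}\label{Ghat}
|\widehat\G(\ze)|\les\jb\ze^{-1}\mu(\ze)^{-1}\les\jb n^{2\eps}\jb\ze^{-\eps}g(\ze).
\end{equation}
So $\G$ maps $Y^{\sigma+2\eps}$ to $X^\sigma$, with a further gain of $\eps$ space-time derivatives.

The letters $A,B,K,M$ denote dyadic numbers $\ge1$. The projection $P_K$ restricts to $K\le\jb n<2K$, which we abbreviate as $\ze\sim K$, and $P_{\le x}=\sum_{K\le x}P_K$. We put $g_K=g\ind_{\ze\sim K}$. We also fix a smooth $\psi$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and write $\psi_R=\psi(|\nabla|/R)$.

\begin{lemma}\label{LEM:count}
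If $M\le K$, then $(g_K*g_M)(\ze)\les M^2K^{-1}\min(M,\jb n)^{-1}$.
\end{lemma}

See Appendix \ref{SEC:A}. For $M\le K$ we have
\begin{equation}\label{Str}
\begin{gathered}
\|P_Kv\|_{L^\infty_tL^2_x}\les K^{-\frac12}\|v\|_X,\qquad\|v\|_{L^4}\les\|v\|_X,\qquad\|P_Kv\|_{L^\infty}\les K\|v\|_X,\\
\|P_Kv\,P_Mv'\|_{L^2}\les(M/K)^{\frac12}\|v\|_X\|v'\|_X .
\end{gathered}
\end{equation}
The first and third bounds follow from Cauchy--Schwarz. The second is the Strichartz estimate \cite[Lemma 2.4]{OWZ}. The last follows from the second if $M\sim K$, and from Lemma \ref{LEM:count} otherwise. Since $\sum g_K\les K^2$, we also have $\|P_K\|_{S_4(L^2,Y)}\les K^{1/4}$.

\subsection{The noise}
Let $\xi$ be a white noise on $\T^4$, $H=L^2(\T^4)$, and $D$ the Malliavin derivative.

\begin{definition}\label{DEF:adm}
The field $z=\vartheta\,\G(\ind_{[0,T]}\varphi(|\nabla|)\xi)$ is \emph{admissible with cutoff $N$} if $0<T\le T_0$, $0\le\vartheta\le T^{-\eps}$, and $\varphi$ is a real function supported in $[0,N]$ with
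\[
|\varphi(\rho)|\le C_0\jb\rho^\be,\qquad \operatorname{Var}_{[L,4L]}\varphi\le C_0L^\be\quad(L\ge1).
\]
Here $C_0$ is a large absolute constant.
\end{definition}

Put $S(\ze)=\jb n^{2\be}\jb\ze^{-2+2\eps}\mu(\ze)^{-2}$. Multiplication by $\vartheta\ind_{[0,T]}$ is uniformly bounded from $L^2_t$ to $H^{-\eps}_t$. Hence $Dz$ is a uniformly bounded operator on $H$ followed by the Fourier multiplier $S^{1/2}$. In upper bounds for Wick products of $z$, we may therefore treat the coefficients $\widehat z(\ze)$ as independent with variance $S(\ze)$.

We have $S\prec\jb n^{-1+2\be}g$ and $\sum_\tau S\prec\jb n^{-2+2\be}$. With Lemma \ref{LEM:count} and a dyadic summation, this gives
\begin{align}
(S*g_K)(\ze)&\prec\begin{cases}K^{2\be}A^{-1},&\ze\sim A\les K,\\ KA^{-2+2\be},&\ze\sim A\ges K,\end{cases}\label{C1}\\
(S*S)(\ze)&\prec\jb n^{-2+4\be},\qquad \sup S*S*g_K\prec K^{4\be},\label{C2}\\
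\sum_{\ze'\sim A}S(\ze-\ze')&\prec A^3K^{-2+2\be},\qquad\ze\sim K\ges A.\label{C3}
\end{align}

\subsection{Tools from stochastic analysis}
All our random objects are polynomials in $\xi$ of bounded degree. For such polynomials, with values in a Banach space, all moments are equivalent \cite[Section 3.2]{PG}. We combine this with Bernstein's and Sobolev's inequalities. If $F$ has spatial frequencies $\les K$, then
\begin{equation}\label{hyp}
\|F\|_{L^\infty}\prec\sup_{t,x}\big(\E|\jb{\dt}^{\eps/4}F(t,x)|^2\big)^{\frac12},\qquad
\|F\|_{L^2_tL^\infty_x}\prec\big(\E\|F\|_{L^2}^2\big)^{\frac12}.
\end{equation}
The first bound holds also for Hilbert-valued $F$. The second requires that the law of $F$ be invariant under spatial translations.

For Hilbert-valued $F$, the Gaussian Poincar\'e inequality \cite{Nua} reads
\begin{equation}\label{Poin}
\E\|F-\E F\|^2\le\E\|DF\|_\HS^2 .
\end{equation}

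The next lemma is the non-commutative Khintchine inequality \cite{HP}, combined with decoupling \cite[Chapter 4]{PG} and the bound $\|O\|_{S_p}\le\|O\|_\op^{1-2/p}\|O\|_\HS^{2/p}$. It is a form of the random tensor estimate of \cite{DNY}; see \cite{Kan}.

\begin{lemma}\label{LEM:NC}
Let $k\in\{1,2\}$, let $E,F$ be separable Hilbert spaces, and let $\mathsf T\in H^{\otimes k}\otimes E\otimes F$. Suppose that, for each $I\subset\{1,\dots,k\}$, the associated operator $E\otimes H^{\otimes I}\to F\otimes H^{\otimes I^c}$ has norm at most $\lambda$. Then the multiple Wiener integral $I_k(\mathsf T):E\to F$ satisfies
\[
\big(\E\|I_k(\mathsf T)\|_\op^p\big)^{1/p}\les_p\lambda^{1-2/p}\|\mathsf T\|^{2/p},\qquad2\le p<\infty .
\]
\end{lemma}

For $k=1$, the hypothesis says that $\E\|I_1(\mathsf T)e\|^2\le\lambda^2\|e\|^2$ for all $e$, and likewise for the transpose.

Finally, let $p$ be a Banach-valued polynomial of degree at most $d$ in one real variable. Lagrange interpolation gives
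\begin{equation}\label{poly}
\|p(1)-p(0)\|\les_d\Lambda^{-1}\sup_{[0,\Lambda]}\|p\|,\qquad\Lambda\ge1 .
\end{equation}

\section{Local well-posedness of SNLW, $\al>-\frac1{30}$}\label{SEC:3}

\subsection{On the stochastic terms}
Let $z$ be admissible. We introduce
\[
\Theta=z^2-\E z^2,\qquad Z=\sum_KP_KzP_{\le\ell(K)},\qquad\Theta^\circ=\Theta-2ZZ^*,
\]
\[
W=\sum_{M<K}P_K\Theta^\circ P_M,\qquad W_0=\sum_KP_K\Theta^\circ P_K .
\]
Then $\Theta^\circ=W+W^*+W_0$. The second counterterm is
\[
\gamma=\E[\Theta\,\G\Theta],
\]
a function of $t$ alone. We write $(E_1,\A_1)=(Z,L^2)$ and $(E_2,\A_2)=(W,X)$.

\begin{lemma}\label{LEM:1}
Let $M\le K$ and $A\les K$. Then $\|P_Kz\|_{L^\infty}\prec K^{\frac12+\be}$, and the following bounds hold:
\[
\begin{array}{lllll}
&\text{operator}&\text{spaces}&\|\cdot\|_\op\prec&\|\cdot\|_\HS\prec\\[2pt]
\mathrm{(i)}&P_KzP_A&L^2\to Y&K^\be\big(A^{-1/2}+(A/K)^{3/2}\big)&K^\be A^{3/2}\\
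\mathrm{(ii)}&P_KzP_M&X\to Y&K^\be M^{-1}&K^\be M^{1/2}\\
\mathrm{(iii)}&P_K\Theta^\circ P_M&X\to Y&K^{2\be}M^{-1/2}&K^{2\be}M
\end{array}
\]
Moreover,
\begin{equation}\label{Linf}
\|P_K\G ZP_A\|_{L^2\to L^\infty}\prec K^{-\frac12+\be}A^{\frac32},\qquad
\|P_K\G WP_M\|_{X\to L^\infty}\prec K^{-\frac12+2\be}M .
\end{equation}
\end{lemma}

The transposes obey the same bounds. In particular,
\begin{equation}\label{Ei}
\|P_KE_iP_M\|_{\A_i\to Y}\prec K^{i\be}M^{-\frac12}.
\end{equation}

\begin{lemma}\label{LEM:2}
Let $i,j\in\{1,2\}$ and $R=R(A,M)=100(AM)^{3/2}$.
\begin{itemize}
\item[(i)] $\|P_A(E_i^*\G E_j-\ind_{i=j=2}\gamma)P_M\|_{\A_j\to\A_i^*}\prec(AM)^{-\frac12+6\be}$.
\item[(ii)] The operator $P_Az\psi_R\G E_jP_M:\A_j\to L^2$ has operator norm $\prec(AM)^{-1/2}$ and $S_4$-norm $\prec(A/M)^{1/2}$.
\end{itemize}
\end{lemma}

For a spatially homogeneous field $U=z+w$, put
\[
V=U^2-\E U^2,\qquad V_1=V-\Theta,\qquad F^K=(P_{K/2}+P_K+P_{2K})(V_1-2zP_{\le\ell(K)}w)\quad(K\ge16).
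\]
For dyadic $\mu<K$, let $Q_\mu$ project onto modulations in $[\mu,2\mu)$. Let $Q_K$ project onto all modulations $\ge K$.

\begin{definition}
The field $U$ is \emph{good} if, for all $K$ and all $\mu\le K$,
\begin{equation}\label{good}
\|P_Kw\|_{L^\infty}\prec K^r,\qquad\|P_KV_1\|_{L^2_tL^\infty_x}\prec K^{1-\eta},\qquad\|Q_\mu F^K\|_{L^2_tL^\infty_x}\prec K^{\frac12-\eta}\mu^{\frac12}.
\end{equation}
\end{definition}

The renormalized Picard iterates are $U_{-1}=0$, $U_0=z$, and
\begin{equation}\label{Pic}
U_{j+1}=z-\G\big(U_j^3-3c_jU_j+9\gamma U_{j-1}\big),\qquad c_j(t)=\E[U_j(t,x)^2].
\end{equation}
They are spatially homogeneous odd polynomials in $\xi$.

\begin{lemma}\label{LEM:3}
For each $j\ge0$, the fields $(1-\lambda)U_j+\lambda U_{j+1}$ are good, uniformly in $0\le\lambda\le1$.
\end{lemma}

These three lemmas are proved in Section \ref{SEC:4}. The proof of Lemma \ref{LEM:3} uses Proposition \ref{PROP:lin} below, which depends only on Lemmas \ref{LEM:1} and \ref{LEM:2}.

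\subsection{Linear and multilinear estimates}
The unknown is a triple $\vv=(v^\sharp,a,b)$ in the Hilbert space
\[
\X^{\kk,\sigma}=X^\kk\times L^2_tH^{-1/6}_x\times X^{-\sigma}.
\]
It represents the function
\[
v=J\vv=v^\sharp+v^\flat,\qquad v^\flat=\G(Za+Wb).
\]
Given a good $U$, define the symmetric operator $\widetilde V=V_1-2Zw-2wZ^*$, and set
\[
\LL\vv=-3\big(\G f,\ 2Z^*v+2wv,\ v\big),\qquad f=(W^*v-\gamma b)+W_0v+\widetilde Vv+2wZ^*v .
\]
By construction,
\begin{equation}\label{JL}
J\LL\vv=-3\G(Vv-\gamma b).
\end{equation}

\begin{proposition}\label{PROP:lin}
Let $U$ be good, $2\be<\kk\le\frac1{10}$, and $\|\vv\|_{\X^{\kk,q}}\le1$. Then $\|P_Kv^\flat\|_X\prec K^{2\be}$ and
\[
\|Z^*v\|_{L^2H^{1/4}}+\|wv\|_{L^2H^{-1/6+\eps}}+\|f\|_{Y^{\kk+2\eps}}\prec1 .
\]
In particular, $\LL$ is bounded from $\X^{\kk,q}$ to its subspace $\X^{\kk,\kk}$.
\end{proposition}

\begin{proof}
The bound on $v^\flat$ is \eqref{Ei}, and it shows that $v\in L^2H^{1/4}$. By \eqref{Ei}, the contribution of $v^\sharp$ to $\|P_AZ^*v\|_{L^2}+\|P_A(W^*v-\gamma b)\|_Y$ is $\prec\sum_KK^{2\be-\kk}A^{-1/2}$. By Lemma \ref{LEM:2}(i), the rest is $\prec\sum_M(AM)^{-\frac12+6\be}M^q$. Both sums converge, because $\kk>2\be$ and $q<\frac12-6\be$. Hence $Z^*v\in L^2H^{1/4}$ and $W^*v-\gamma b\in Y^{1/4}$. Lemma \ref{LEM:1}(iii) gives $W_0v\in Y^{1/4}$.

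Since $r<\frac16$, multiplication by $w$ maps $L^2H^{1/4}$ into $L^2H^{-1/6+\eps}\subset Y^{1/4}$. This handles $wv$ and $wZ^*v$. As $\kk+2\be<\eta$, it remains to prove
\begin{equation}\label{Vt}
\|P_K\widetilde VP_M\|_{X\to Y}\prec\max(K,M)^{-\eta}.
\end{equation}
By symmetry we assume $M\le K$. Write $\ell=\ell(K)$ and $w_{\le\ell}=P_{\le\ell}w$, and note that $K^\be\ell^{r-1/2}\le K^{-\eta}$. By \eqref{Ei}, $P_KwZ^*P_M$ has norm $\prec K^{r-\frac12+\be}\le K^{-\eta}$. If $M\ge K/8$, the same bound holds for $P_KZwP_M$, and $P_KV_1P_M$ has norm $\prec K^{1-\eta}K^{-1}$ by \eqref{good} and \eqref{Str}.

Now let $M<K/8$. Then
\begin{equation}\label{split}
P_K(V_1-2Zw)P_M=P_KF^KP_M+2P_K(zw_{\le\ell}-Zw)P_M .
\end{equation}
For $v=P_Mv$, the last operator gives $2P_K(zy)$ with $y=w_{\le\ell}v-P_{\le\ell}(wv)$. If $M\ll\ell$, then $y$ has frequency $\sim\ell$ and $\|y\|_{L^2}\prec\ell^r\|v\|_{L^2}$. Lemma \ref{LEM:1}(i) yields
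\begin{equation}\label{comm}
\|P_K(zw_{\le\ell}-Zw)P_M\|_{L^2\to Y}\prec K^\be\ell^{r-\frac12}\le K^{-\eta}\qquad(M\ll\ell).
\end{equation}
If $M\ges\ell$, then $\|y\|_{L^2}\prec M^{r-1/2}\|v\|_X$, and so $\|P_K(zy)\|_Y\prec K^\be\ell^{r-1/2}\|v\|_X$.

Finally consider $\int Q_\mu F^K\,vv'$, where $v=P_Mv$ and $v'=P_Kv'$ have norm one in $X$. For $\mu\les M$, H\"older's inequality gives the bound $K^{\frac12-\eta}\mu^{\frac12}(KM)^{-\frac12}\les K^{-\eta}$. For $\mu\gg M$, one of $v,v'$ has modulation $\ges\mu$. We place that factor in $L^2$, gaining $\mu^{-1/2}$, and the other in $L^\infty_tL^2_x$. Thus
\begin{equation}\label{himod}
\|P_K(Q_\mu F^K)P_M\|_{X\to Y}\prec K^{-\eta}M^{-\frac12}\qquad(\mu\gg M).
\end{equation}
This proves \eqref{Vt}.
\end{proof}

For the rest of this section, $2\be<\kk\le\frac1{15}$ and $\X=\X^{\kk,\kk}$.

\begin{proposition}\label{PROP:multi}
Let $U$ be good, and let $v,v',v''$ be represented by elements of the unit ball of $\X$. There is $c>0$ such that
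\[
\|vv'\|_{L^2}+\|Uvv'-Z(vv')\|_{Y^{\kk+2\eps}}\prec1,\qquad\|\ind_{[0,T]}vv'v''\|_{Y^{\kk+2\eps}}\prec T^c .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: integrability.} The part of $P_Kv^\flat$ coming from $P_Ma$ has size $K^\be M^{-1/3}$ in $X$ and $K^{-\frac12+\be}M^{5/3}$ in $L^\infty$, by \eqref{Ei} and \eqref{Linf}. For $P_Mb$ these sizes are $K^{2\be}M^{-\frac12+\kk}$ and $K^{-\frac12+2\be}M^{1+\kk}$. We interpolate between $L^2$ and $L^\infty$ for $b$, and also for $a$ when $M\le K^{1/2}$. For $a$ with $M>K^{1/2}$ we use the $L^2$ and $L^4$ bounds in \eqref{Str}. The result is
\begin{equation}\label{flat}
\|P_Kv^\flat\|_{L^4}\prec K^{-\frac1{10}},\qquad\|P_Kv^\flat\|_{L^{8/3}}\prec K^{-\frac{23}{60}}.
\end{equation}
Call a dyadic piece of some $v^\sharp$ or $v^\flat$ \emph{controlled}. A controlled $u$ of frequency $M$ satisfies
\[
\|u\|_X\prec M^\kk,\qquad\|u\|_{L^4}\prec M^{-\kk},\qquad\|u\|_{L^{8/3}}\prec M^{-\frac14-\kk}.
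\]

\emph{Step 2: products.} Let $u$ be controlled of frequency $M$, let $h\in X$ have frequency $K$, and put $L=\max(M,K)$. Then $\|uh\|_{L^2}\prec L^{-\kk/2}\|h\|_X$. This follows from the $L^4$ bounds if $M\ge L^{1/2}$, and from the bilinear bound in \eqref{Str} otherwise.

Let $y$ denote a dyadic piece of a test function of norm one in $X^{-\kk-2\eps}$. For controlled $u,u'$, with $L$ the larger frequency in each product, we obtain
\begin{equation}\label{prod}
\|uu'\|_{L^2}\prec L^{-3\kk/2},\qquad\|uy\|_{L^2}\prec L^{\kk/2}.
\end{equation}
In the first bound we use \eqref{flat} instead when the higher factor is a piece of some $v^\flat$. If the two frequencies are comparable, Bernstein's inequality also gives
\begin{equation}\label{Bern}
\|P_B(uu')\|_{L^2}+\|P_B(uy)\|_{L^2}\prec B^{\frac32}L^{-1+2\kk}.
\end{equation}
Summing, we find that $vv'\in L^2$, and that $v$ times a test function lies in $L^2H^{-1/5}$.

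For the cubic term, let $L$ be the largest frequency of the three controlled pieces; the test function has frequency $\les L$. By \eqref{prod}, the integral is $\prec L^{-3\kk/2}L^{\kk/2}$. It is also $\prec TL^C$ by the $L^\infty$ bounds. Interpolation gives the claim.

\emph{Step 3: the quadratic term.} Let $v_1,v_2,v_3$ have frequencies $K_1\ge K_2\ge K_3$. Two of them are controlled, and the other is a piece of the test function. By \eqref{prod}, $|\int wv_1v_2v_3|\prec K_1^{r-\frac12+\frac32\kk}$, which is summable. Put
\[
I=\int zv_1v_2v_3,\qquad I_i=\int P_{\le\ell(K_i)}(zv_i)\,v_jv_k\qquad(\{i,j,k\}=\{1,2,3\}).
\]
Summed over all pieces, the $I_i$ in which $v_i$ is the test function give the pairing with $Z(vv')$. The other $I_i$ give the pairing of $Z^*v\in L^2H^{1/4}$ with $v'$ times the test function, and the symmetric term. These are bounded by Step 2. So it suffices to bound $I-I_1-I_2-I_3$ by a negative power of $K_1$. We may take $K_1$ large.

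Suppose $L=\max(K_j,K_k)\ge K_1^{7/8}$. Then $I_i=0$ unless $K_j\sim K_k$. By \eqref{Ei}, \eqref{prod}, and \eqref{Bern},
\[
|I_i|\prec K_1^{\be+\kk}\max_BB^{-\frac12}\min\big(L^{\frac\kk2},B^{\frac32}L^{-1+2\kk}\big)\le K_1^{\be+\kk}L^{-\frac13+\kk}\le K_1^{-\frac18}.
\]
This covers $I_2$ and $I_3$, and also $I_1$ if $K_2\ge K_1^{7/8}$. Next, $I-I_1$ involves only frequencies $\ell(K_1)<B\les K_2$ of $zv_1$. Hence Lemma \ref{LEM:1}(i) gives
\[
|I-I_1|\prec K_1^\be(K_2/K_1)^{\frac32}\|v_1\|_X\|v_2v_3\|_{L^2}.
\]
By \eqref{prod}, this is $\prec K_1^{\be-\kk/2}$ if $v_1$ is a piece of the test function or of some $v^\sharp$. If $v_1$ is a piece of some $v^\flat$ and $K_2<K_1^{7/8}$, it is $\prec K_1^{\be+\frac32\kk-\frac3{16}}$. In the remaining case we estimate $I$ directly, using \eqref{flat}:
\[
|I|\prec K_1^{\frac12+\be}\|v_1\|_{L^{8/3}}\|v_2\|_{L^{8/3}}\|v_3\|_{L^4}\prec K_1^{\frac9{60}}K_2^{-\frac14+\kk}\le K_1^{\frac9{60}-\frac78\cdot\frac{11}{60}}.
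\]
All these exponents are negative.
\end{proof}

\subsection{The error of a high Picard iterate}
Let $d_j=U_{j+1}-U_j$, so that $d_{-1}=z$.

\begin{proposition}\label{PROP:res}
Let $\delta>0$. There are $m\ge1$, independent of $\chi$, and a triple $\dd_m$ with third component $-3d_{m-1}$, such that
\[
J\dd_m=d_m,\qquad\E\|\dd_m\|_\X\les N^\delta
\]
for every admissible $z$ with cutoff $N$. The triple $\dd_m$ is a polynomial in $\xi$, $\vartheta$, and $\varphi$.
\end{proposition}

\begin{proof}
Put $\dd_0=(d_0+3\G Wz,0,-3z)$. Its spatial frequencies are $\les N$, and $\E\|\dd_0\|_\X\les N^C$ for an absolute constant $C$.

Let $U^\lambda=U_j+\lambda d_j=z+w^\lambda$, with associated $V^\lambda$ and $\LL^\lambda$, and let $\nu^\lambda(t)=\E[U^\lambda d_j]$. Differentiating \eqref{Pic} along this segment gives
\[
d_{j+1}=-\G\Big(\int_0^1(3V^\lambda d_j-6\nu^\lambda U^\lambda)\,d\lambda+9\gamma d_{j-1}\Big).
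\]
Since $\nu^\lambda$ does not depend on $x$, we have $Z\nu^\lambda=z\nu^\lambda$. By \eqref{JL}, the recursion
\begin{equation}\label{rec}
\dd_{j+1}=\int_0^1\Big(\LL^\lambda\dd_j+6\big(\G(\nu^\lambda w^\lambda),\nu^\lambda,0\big)\Big)d\lambda
\end{equation}
defines triples with $J\dd_j=d_j$ and third component $-3d_{j-1}$.

\emph{A strong bound.} The function $\nu^\lambda$ is the expected spatial mean of $Z^*d_j+w^\lambda d_j$. Lemma \ref{LEM:3} and Proposition \ref{PROP:lin} therefore give $\|\nu^\lambda\|_{L^2}\les\E\|\dd_j\|_\X$.

Let $\|\cdot\|_+$ be the norm of $\X$ with $\eps$ more space-time derivatives in the first and third components, and $\eps$ more space derivatives in the second. By Proposition \ref{PROP:lin} and \eqref{Ghat}, one step of \eqref{rec} produces this gain in the first two components, and hence in $d_{j+1}=J\dd_{j+1}$. The next step transfers it to the third component. By the equivalence of moments,
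\[
\E\|\dd_{j+2}\|_+\les\E\|\dd_j\|_\X .
\]

\emph{A weak bound.} Let $\|\cdot\|_-$ be the norm of $H^{-C}(\T^4)\times L^2H^{-C}\times H^{-C}(\T^4)$, with $C$ a large absolute constant. We claim that $\E\|\dd_{j+1}\|_-\les1$ for $j\ge0$.

By \eqref{good}, $d_j$ and $d_{j+1}$ are bounded in $L^2H^{-1}$, which handles the third component $b$. Since $2\int_0^1(U^\lambda d_j-\nu^\lambda)d\lambda=V^1-V^0$, the second component is
\[
a=-3(V^1-V^0)+6(zd_j-Z^*d_j).
\]
The first term is bounded in $L^2H^{-1}$ by \eqref{good}. The piece $P_A$ of the second involves only frequencies $\les A^{4/3}$ of $z$ and $d_j$. So $\|P_Aa\|_{L^2}$ is bounded by a fixed power of $A$.

The first component is $d_{j+1}-\G(Za+Wb)$. Its piece $P_K$ involves only frequencies $\les K$ of $a$, $b$, $z$, and $\Theta$. Also $\|P_K\Theta\|_{L^2}\prec K^{3/2}$, because $\sum_\tau S*S\les1$. By Bernstein's inequality, this piece is bounded in $L^1_tL^2_x$ by a fixed power of $K$. The claim follows.

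Interpolating the two bounds, we find $\E\|\dd_{j+2}\|_\X\les(\E\|\dd_j\|_\X)^{1-c}$, where $c>0$ is independent of $j$ and $\chi$. Hence $\E\|\dd_{2k}\|_\X\les N^{C(1-c)^k}$. Take $m=2k$ large.
\end{proof}

\subsection{Proof of Theorem \ref{THM}}
Choose $\be\in(-\al,\frac1{30})$ and $\kk\in(2\be,\frac1{15}]$ with $\kk\le s-\frac12$. Put $\delta=\al+\be>0$. Take $m$ from Proposition \ref{PROP:res}, applied with $\delta/2$, and set $T_0=1/(m+4)$. Let $U=U_m=z+w$ and
\[
v_{\rm lin}=\chi(t)\Big(\cos(t|\nabla|)u_0+\frac{\sin(t|\nabla|)}{|\nabla|}u_1\Big)\in X^\kk .
\]
With $v=J\vv$, define a cubic polynomial map on $\X$ by
\begin{equation}\label{Phi}
\begin{split}
\Phi(\vv)={}&(v_{\rm lin},0,0)+\dd_m+\LL\vv-3\big(\G(Uv^2-Z(v^2)),\,v^2,\,0\big)\\
&-\big(\G(w+\ind_{[0,T]}(v^3+v)),\,1,\,0\big).
\end{split}
\end{equation}

\emph{Step 1: a fixed point solves the equation.} If $\vv=\Phi(\vv)$, then $b=-3(d_{m-1}+v)$. Using \eqref{JL}, $Z1=z$, and \eqref{Pic}, we see that $u=U+v$ satisfies $u=v_{\rm lin}+z-\G F$, where
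\[
F=u^3-v^3-3c_mu+9\gamma u+U+\ind_{[0,T]}(v^3+v).
\]
The functions $U$, $c_m$, and $\gamma$ are supported in $0\le t\le(2m+3)T_0$, so $F$ vanishes for $-2T_0\le t<0$. Therefore $\G F$ is the usual Duhamel integral on $[0,T]$.

Take $\vartheta=1$ and $\varphi=\varphi_N:=\jb\rho^{-\al}\ind_{\rho\le N}$. Then $u$ solves \eqref{SNLWN} on $[0,T]$, with
\begin{equation}\label{sigma}
\sigma_N=c_m-3\gamma .
\end{equation}
By causality, $\sigma_N(t)$ does not depend on $T\ge t$. We have $u\in L^4$, since $U$ is bounded and $v\in L^4$. Uniqueness in $L^4$ follows from the Strichartz estimate for the Duhamel integral from $L^{4/3}$ to $L^4$.

\emph{Step 2: convergence of the maps.} Consider $\Xi=(\Phi,J,w)$. We measure $\Phi$ by the norms of its multilinear coefficients, $J$ as an operator from $\X$ to $X^{-\kk}$, and $w$ in $C_tH^{-1/6}_x$. The preceding results give $\E\|\Xi\|\les N^{\delta/2}$ for every admissible $z$ with cutoff $N$. Moreover, $\Xi$ is a polynomial in $\xi$, $\vartheta$, and $\varphi$.

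Let $\Xi_N$ correspond to $\varphi_N$. For $N\le N'\le2N$ and $0\le\lambda\le N^\delta$, the multiplier $\varphi_N+\lambda(\varphi_{N'}-\varphi_N)$ is admissible with cutoff $2N$. By \eqref{poly},
\[
\E\|\Xi_{N'}-\Xi_N\|\les N^{-\delta/2}.
\]
Dyadic summation extends this to all $N'\ge N$, and it holds for all moments. Hence $\Xi_N$ converges almost surely and $\E\sup_N\|\Xi_N\|\les1$, uniformly in $T$ and in $0\le\vartheta\le T^{-\eps}$.

\emph{Step 3: the fixed point.} Apply \eqref{poly} in $\vartheta$, with $\Lambda=T^{-\eps}$, to the whole sequence $(\Phi_N)_N$. At $\vartheta=0$ we have $v=v^\sharp$, and the map differs by $O(T^c)$ from
\[
\Phi^0(\vv)=\big(v_{\rm lin},\,-3(v^\sharp)^2-1,\,-3v^\sharp\big).
\]
Thus, at $\vartheta=1$, we get $\E\sup_N\|\Phi_N-\Phi^0\|\les T^\theta$ for some $\theta>0$.

The map $\Phi^0$ has a unique fixed point, and its derivative there is nilpotent. By the implicit function theorem, there is $\eps_*=\eps_*(u_0,u_1)>0$ such that every cubic map within $\eps_*$ of $\Phi^0$ has a unique fixed point nearby. This fixed point depends continuously on the map.

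Let $\Omega_T$ be the event that $\Xi_N$ converges, that $\sup_N\|\Phi_N-\Phi^0\|<\eps_*$, and that $z_N$ converges in $C_tH^{\al-\frac12-}$. The last condition holds almost surely by the standard bound on the stochastic convolution. Markov's inequality gives the bound on $\mathbb P(\Omega_T)$.

On $\Omega_T$, the fixed points $\vv_N$ converge in $\X$. Hence $u_N-z_N=w_N+J_N\vv_N$ converges in $C([0,T];H^{-1/6})$. Finally, $\lim z_N-\Psi$ is the massless Duhamel integral of $\Psi$, which lies in $C([0,T];L^2)$. This proves (i)--(iii). \qed

\section{Regularities of the stochastic terms}\label{SEC:4}

\subsection{Basic random operators}
\begin{proof}[Proof of Lemma \ref{LEM:1}]
The bound on $P_Kz$ follows from \eqref{hyp}. By \eqref{C1} and \eqref{C3}, the two second moments in Lemma \ref{LEM:NC} are $K^{2\be}A^{-1}$ and $A^3K^{-3+2\be}$ in case (i). In case (ii) they are $K^{2\be}M^{-2}$ and $MK^{-3+2\be}$. The same sums, with $\sum g_K\les K^2$, give the Hilbert--Schmidt bounds.

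For (iii), write $\ell=\ell(M)$, so that
\[
P_K\Theta^\circ P_M=P_K(\Theta-2zP_{\le\ell}z)P_M .
\]
The Hilbert--Schmidt bound follows from \eqref{C2} for $\Theta$, and from (i) for the second term. By Cauchy--Schwarz and \eqref{C3}, the expectation of this operator has norm $\prec(KM)^\be(\ell/K)^{3/2}(\ell/M)^{3/2}\le K^{2\be}M^{-3/4}$.

The centered part lies in the second chaos. Its tensor is bounded by
\[
\ind_{\ze+\ze'+\ze_1+\ze_2=0}\,|1-m_1-m_2|\,\big(g_K(\ze)g_M(\ze')S(\ze_1)S(\ze_2)\big)^{\frac12},
\]
where $m_i$ is the symbol of $P_{\le\ell}$ evaluated at $n'+n_i$. We apply Lemma \ref{LEM:NC}. By \eqref{C2}, the two operators that separate $\ze'$, respectively $\ze$, from the other three variables have norms $\prec K^{2\be}M^{-1/2}$ and $M^{2\be}K^{-1/2}$.

By symmetry, it remains to bound the operator from $(\ze',\ze_1)$ to $(\ze,\ze_2)$. It is block diagonal in $\ze_*=\ze'+\ze_1$. On a block with $m_1=0$, the spatial part of $\ze_*$ is $\ges\ell$. By \eqref{C1}, the squared norm of the block is at most
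\[
(S*g_M)(\ze_*)\,(S*g_K)(\ze_*)\prec(KM)^{2\be}\ell^{-2}\le K^{4\be}M^{-1}.
\]
On a block with $m_1=1$, the multiplier is $m_2$, which forces $|n-n'|\les\ell$. Then $K\sim M$, and all four spatial frequencies are $\sim M$ unless $M\les1$. Split $n$ and $n'$ into cubes $\mathcal Q$ of side $\ell$. Each cube interacts with boundedly many others. So the block has norm
\[
\prec M^{-2+2\be}\sup_{\mathcal Q}\sum_{n\in\mathcal Q,\,\tau}g_M\les M^{2\be}(\ell/M)^3=M^{2\be-\frac34}.
\]
This proves (iii).

For \eqref{Linf}, view the value of the output at $(t,x)$ as a linear functional of the input, and apply \eqref{hyp}. We have $\jb\tau^{\eps/2}|\widehat\G|^2\prec K^{-1}g$ for $\ze\sim K$. By \eqref{C3} and \eqref{C2}, the second moment is $\prec K^{-1+2\be}A^3$ for $P_K\G zP_A$, and $\prec K^{-1+4\be}M^2$ for $P_K\G\Theta P_M$. The term $ZZ^*$ is handled by combining the first of these bounds with \eqref{Ei}.
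\end{proof}

\subsection{Second order operators}
Define the deterministic operators
\[
\Pi_Rf=\E[z\,\psi_R\G(zf)],\qquad\Sigma f=\E[\Theta\,\G(\Theta f)].
\]
Thus $\gamma=\Sigma1$. The following lemma is proved in Appendix \ref{SEC:B}.

\begin{lemma}\label{LEM:cone}
For $R\ge1$, we have $\|\Pi_R\|_{L^2\to L^2}\prec R^{-1+2\be}$. Moreover, $\|(\Sigma-\gamma)P_M\|_{X\to Y}\prec M^{-1+4\be}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LEM:2}]
Split $\G=(1-\psi_R)\G+\psi_R\G$. By \eqref{Ei}, the first part contributes $R^{4\be}(AM)^{-1/2}\les(AM)^{-\frac12+6\be}$ to (i). For the second part, note that
\[
\psi_RZP_M=\psi_RzP_M,\qquad\psi_RWP_M=\psi_R(\Theta-2zZ^*)P_M .
\]
The operator $Z^*P_M:X\to L^2$ has norm $\prec M^\be$, and its range has frequencies $\les M$. The same applies to the transposes on the left. With $\Theta_1=z$ and $\Theta_2=\Theta$, it is therefore enough to estimate
\[
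\mathsf T_{ij}=P_{A'}\Theta_i\psi_R\G\Theta_jP_{M'}:\A_j\to\A_i^*,\qquad A'\le A,\ M'\le M .
\]
We lose a factor of at most $(AM)^\be$. There is no loss for $\mathsf T_{22}$, which occurs only with $A'=A$ and $M'=M$. We expand $\mathsf T_{ij}$ by Wick's formula.

\emph{No contraction.} We use \eqref{C2}, \eqref{C3}, and $\sum_{\ze\sim K}|\widehat\G|^2\les K$. The expected square of the Hilbert--Schmidt norm is
\[
\prec\sum_{K\ges R}K\cdot A^3K^{-2+4\be}\cdot M^3K^{-2+4\be}\les(AM)^{-\frac32+12\be}.
\]
Even after the loss, the norm is $\prec(AM)^{-1/2}$.

\emph{One contraction.} Up to constants, the terms are $\Pi_R$ for $\mathsf T_{11}$, $\Pi_Rz$ for $\mathsf T_{12}$, $z\Pi_R$ for $\mathsf T_{21}$, and the Wick ordered operator ${:}z\Pi_Rz{:}$ for $\mathsf T_{22}$. In the first three, $z$ has frequency $\les AM$. By Lemma \ref{LEM:cone}, they have norm $\prec R^{-1+2\be}(AM)^{\frac12+\be}\les(AM)^{-1+4\be}$, which is again $\prec(AM)^{-1/2}$ after the loss.

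For the last term, recall that $\Pi_R$ is diagonal in the spatial frequency and that $\sum_\tau S\prec\jb n^{-2+2\be}$. The expected square of its Hilbert--Schmidt norm is
\[
\prec\|\Pi_R\|_\op^2\sum_{\ze_1,\ze_2}g_A(\ze_1)g_M(\ze_2)\sum_n\jb{n+n_1}^{-2+2\be}\jb{n-n_2}^{-2+2\be}\prec(AM)^{-1+6\be}.
\]

\emph{Two contractions.} This occurs only for $\mathsf T_{22}$, and gives $\Sigma-\E[\Theta(1-\psi_R)\G\Theta]$. By Cauchy--Schwarz and \eqref{C2}, the second operator has norm $\prec R^{4\be}(AM)^{-1/2}$ on our block. The operator $\Sigma-\gamma$ vanishes on the block unless $A=M$, in which case Lemma \ref{LEM:cone} applies.

This proves (i) and the operator bound in (ii).

For the $S_4$-bound, only $P_A\Pi_R$ and $P_A\Pi_Rz$ remain. For $L\ge R$, the operator $P_A(\Pi_L-\Pi_{2L})$ has Hilbert--Schmidt norm $\prec AL^{2\be}$ by Lemma \ref{LEM:1}(i), and operator norm $\prec L^{-1+2\be}$. By \eqref{S4} and summation in $L$,
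\[
\|P_A\Pi_R\|_{S_4}\prec A^{\frac12}R^{-\frac12+2\be}\les A^{\frac12}(AM)^{-\frac34+3\be}.
\]
Since $\|P_AzP_M\|_{X\to L^2}\prec A^{1/2}(AM)^\be$ and $4\be<\frac14$, both terms are $\prec(A/M)^{1/2}$.
\end{proof}

\subsection{Picard iterates}
We now prove Lemma \ref{LEM:3}. In this subsection the triples lie in $\X_0=\X^{1/10,q}$. We let $\vv_0=(Dz,0,0)$, viewed as an operator from $H$ to $\X_0$.

\begin{lemma}\label{LEM:first}
If $U$ is good, then $\|\LL\vv_0\|_{S_4(H,\X_0)}\prec1$.
\end{lemma}

\begin{proof}
Write $D_M=P_MDz$. The definition of $S$ and \eqref{S4} give
\begin{equation}\label{DM}
\|D_M\|_{H\to X}\prec M^{-\frac12+\be},\quad\|D_M\|_{S_4(H,X)}\prec M^{\frac14+\be},\quad\|D_M\|_{S_4(H,L^2)}\prec M^{-\frac14+\be}.
\end{equation}
The third component is bounded because $q>\frac14+\be$.

For the second component, Lemma \ref{LEM:1}(i) gives $\|P_AZ^*D_M\|_{S_4}\prec A^{1/2}M^{-\frac12+2\be}$, where $A\le M^{3/4}$. This is summable. For $A\les M$, the operator $P_AwD_M:H\to L^2$ has operator norm $\prec M^{r-1+\be}$ and Hilbert--Schmidt norm $\prec A^{3/2}M^{r-1+\be}$. Hence
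\begin{equation}\label{wD}
\|P_AwD_M\|_{S_4}\prec A^{\frac34}M^{r-1+\be}\qquad(A\les M).
\end{equation}
For $A\gg M$ this norm is $\prec A^rM^{-\frac14+\be}$. Both bounds are summable with the weight $A^{-1/6}$.

In the first component, $f=(W^*+W_0)Dz+(V_1-2Zw)Dz$. By Lemma \ref{LEM:1}(iii), the first term contributes $\sum_{K\le M}K^{\frac1{10}+\frac14}M^{-\frac12+3\be}$, which converges. As $\frac1{10}+\be<\eta$, it remains to show
\begin{equation}\label{goal}
\|P_K(V_1-2Zw)D_M\|_{S_4(H,Y)}\prec\max(K,M)^{-\eta}M^\be .
\end{equation}

We first observe that, for any $F$ of spatial frequency $\sim L$,
\begin{equation}\label{pot}
\|P_KFD_M\|_{S_4(H,Y)}\prec L^{-\frac12}M^{-\frac12+\be}\|F\|_{L^2_tL^\infty_x}.
\end{equation}
Indeed, normalize $F$. The operator norm is $\prec K^{-1/2}M^{-1+\be}$. The squared Hilbert--Schmidt norm is $\les\sum|\widehat F|^2\,(S\ind_{\ze\sim M})*g_K$. By Lemma \ref{LEM:count}, this is $\prec KM^{-2+2\be}$ if $K\ll M$, and $\prec M^{2\be}L^{-1}$ otherwise. Now use \eqref{S4}.

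Let $\ell=\ell(K)$. If $M\ges\ell$, then \eqref{Ei} and \eqref{wD} bound the contribution of $Zw$ by $K^\be M^{-\frac34+r+\be}$, which is acceptable. If $M\ge K/8$, then \eqref{pot} and \eqref{good} bound the contribution of $V_1$ by $M^{\be-\eta}$.

Let $M<K/8$, and use \eqref{split}. For $Q_\mu F^K$, apply \eqref{pot} if $\mu\les M$, and \eqref{himod} with \eqref{DM} if $\mu\gg M$. If $M\ll\ell$, the last term of \eqref{split} is handled by \eqref{comm} and \eqref{DM}. If $M\ges\ell$, only $zw_{\le\ell}$ is left. There $z$ has frequency $\sim K$, and \eqref{pot} gives $K^\be\ell^rM^{-\frac12+\be}\les K^{-\eta}M^\be$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LEM:3}]
The field $U_0=z$ is good. Suppose that $U_0,\dots,U_j$ are good, with associated $V^{(i)}$ and $\LL_i$. Differentiating \eqref{Pic} gives
\[
DU_{i+1}=Dz-\G\big(3V^{(i)}DU_i+9\gamma DU_{i-1}\big).
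\]
Define $\vv_{i+1}=\vv_0+\LL_i\vv_i$. By \eqref{JL} and induction, $J\vv_i=DU_i$, and the third component of $\vv_i$ is $-3DU_{i-1}$. Moreover,
\[
\vv_{i+1}-\vv_0=\LL_i\vv_0+\LL_i(\vv_i-\vv_0).
\]
Lemma \ref{LEM:first} and Proposition \ref{PROP:lin} show that $\|\vv_i-\vv_0\|_{S_4}\prec1$ for $i\le j+1$.

Let $U=z+w$ be a convex combination of $U_j$ and $U_{j+1}$. By \eqref{S4}, for every operator $O$,
\begin{equation}\label{ODw}
\|O\,Dw\|_\HS\prec\|OJ\|_{S_4}.
\end{equation}
We deduce \eqref{good} from this and \eqref{Poin}.

\emph{Step 1: a bound on $J$.} Write $J=J_0+\sum_MJ_M$, where $J_0\vv=v^\sharp$ and $J_M\vv=\G(ZP_Ma+WP_Mb)$. Consider $P_AJ_M:\X_0\to X$. By Lemma \ref{LEM:1} and \eqref{S4}, its $a$-part has operator norm $\prec A^\be M^{-1/3}$ and $S_4$-norm $\prec A^\be M^{2/3}$. Its $b$-part has norms $\prec A^{2\be}M^{q-1/2}$ and $A^{2\be}M^{q+1/4}$.

Suppose that $O$ acts on $X$, with $\|O\|_\op\prec\lambda$ and $\|O\|_{S_4}\prec\lambda B^{3/4}$. Using the $S_4$-norm of the better factor, we obtain
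\begin{equation}\label{OJ}
\|OP_AJ_0\|_{S_4}\prec\lambda A^{-\frac1{10}}B^{\frac34},\qquad
\|OP_AJ_M\|_{S_4}\prec\lambda A^{2\be}B^{\frac14+q}\min(1,B/M)^{\frac12-q}.
\end{equation}
For $B=A$, the total is $\prec\lambda A^{\frac12+r}$, since $\frac34-\frac1{10}=\frac12+r>\frac14+q+2\be$. The hypothesis on $O$ holds if $\|O\|_\op\prec\lambda$ and either $O$ has rank $\les B^3$ or $\|O\|_\HS\prec\lambda B^{3/2}$.

\emph{Step 2: the bound on $w$.} Fix $t$. The map $v\mapsto\jb{\dt}^{\eps/4}P_Kv(t)$ from $X$ to $L^2_x$ has rank $\les K^3$ and norm $\prec K^{-1/2}$. Step 1 and \eqref{ODw} give
\begin{equation}\label{Dw}
\|\jb{\dt}^{\eps/4}P_KDw(t)\|_{\HS(H,L^2_x)}\prec K^r,
\end{equation}
with moments bounded uniformly in $t$. Since $w$ is odd, $\E w=0$. The first bound in \eqref{good} now follows from \eqref{Poin}, spatial homogeneity, and \eqref{hyp}.

\emph{Step 3: the bounds on $V_1$.} By \eqref{hyp}, it suffices to prove
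\[
\E\|P_KV_1\|_{L^2}^2\prec K^{2-2\eta},\qquad\E\|F^K\|_Y^2\prec K^{-2\eta}.
\]
For $\mu=K$ we also use $\|P_{\les K}z\cdot P_{\le\ell(K)}w\|_{L^2}\prec K^{\frac12+\be+r}\le K^{1-\eta}$. Both $P_KV_1$ and $F^K$ are centered, so \eqref{Poin} applies. We have
\[
\tfrac12DV_1=\sum_A\big(P_Aw\cdot Dz+w\,P_ADw+z\,P_ADw\big).
\]
In $DF^K$, the first and third terms occur only for $A>\ell(K)$. For output frequency $K$, we bound the Hilbert--Schmidt norm of each term by $K^{1-\eta}$ in $L^2$, and by $K^{-\eta}$ in $Y$ when it occurs in $DF^K$.

(a) \emph{The term $P_Aw\cdot Dz$.} By \eqref{C1}, its norm in $Y$ is $\prec K^\be A^{r-1/2}$ for $\ell(K)<A\le K$, and $\prec K^{1/2}A^{-1+\be+r}$ for $A>K$. Its norm in $L^2$ is $\prec K^{\frac12+\be+r}$ for $A\les K$, and $\prec K^{3/2}A^{-1+\be+r}$ for $A\gg K$. These bounds suffice.

(b) \emph{The term $w\,P_ADw$.} For $A\les K$, \eqref{Dw} gives $K^{2r}$ in $L^2$. For $A\gg K$ and fixed $t$, apply \eqref{OJ} to $v\mapsto P_K(w(t)P_Av(t))$, with $\lambda=A^{r-1/2}$ and $B=K$. The result decays in $A$ and sums to $K^{2r}$. Since $2r<\frac12-\eta$, this suffices in both norms.

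(c) \emph{The term $z\,P_ADw$, $A\le K$.} In $L^2$, \eqref{Dw} gives $K^{\frac12+\be+r}$. In $Y$, we use Lemma \ref{LEM:1}(ii) and \eqref{OJ}, with $\lambda=K^\be A^{-1}$ and $B=A$. This gives $K^\be A^{r-1/2}\le K^{-\eta}$ for $A>\ell(K)$.

(d) \emph{The term $z\,P_ADw$, $A>K$.} In $Y$, Lemma \ref{LEM:1}(ii) allows $\lambda=A^\be K^{-1}$ and $B=K$. The part $J_0$ contributes $\sum_AA^{\be-\frac1{10}}K^{-1/4}\les K^{-1/4}$. For $J_M$, insert $1=(1-\psi_R)+\psi_R$ with $R=R(K,M)$. The first piece has $A\les(KM)^{3/2}$. By \eqref{OJ} it contributes
\[
\sum_M(KM)^{\frac92\be}K^{-\frac34+q}\min(1,K/M)^{\frac12-q}\les K^{9\be-\frac34+q}.
\]
The exponent is less than $-\eta$ exactly when $\be<\frac1{30}$. By Lemma \ref{LEM:2}(ii) and $\|P_K\|_{S_4(L^2,Y)}\les K^{1/4}$, the second piece contributes $\sum_MK^{1/4}(KM)^{-1/2}M^q\les K^{-1/4}$.

In $L^2$, Lemma \ref{LEM:1}(i) allows $\lambda=A^\be$ and $B=K$. So the bounds for $J_0$ and for the first piece are multiplied by $K$. By Lemma \ref{LEM:2}(ii), the second piece contributes $\sum_M(K/M)^{1/2}M^q\les K^{1/2}$.

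Thus $U$ is good, and the induction is complete.
\end{proof}

\subsection{Variance blowup}
\begin{proof}[Proof of Proposition \ref{PROP:var}]
Fix a nonzero $\phi\ge0$ in $C_c^\infty((T/2,T))$. Let $\mathcal Y_N$ be the space-time integral of $\phi(t)(\Psi_N^3-3\sigma_N\Psi_N)$. Its component in the third Wiener chaos does not depend on $\sigma_N$. With $\omega_j=\jb{n_j}$, It\^o's isometry gives
\[
\E\mathcal Y_N^2\ges\sum_{\substack{n_1+n_2+n_3=0\\|n_j|\le N}}(\omega_1\omega_2\omega_3)^{-2-2\al}\int_{[0,T/2]^3}\Big|\int\phi(t)\prod_{j=1}^3\sin((t-t_j)\omega_j)\,dt\Big|^2dt_1dt_2dt_3 .
\]
For large dyadic $K\le N/4$, keep the terms in which $|n_1|,|n_2|\in[K,2K)$ and the angle between $n_1$ and $n_2$ is at most $cK^{-1/2}$. There are $\ges K^5$ of them. For small $c$ they satisfy $|\varpi|\le1$, where $\varpi=\omega_1+\omega_2-\omega_3$. The inner integral equals
\[
\tfrac14\operatorname{Im}\Big(e^{-i(t_1\omega_1+t_2\omega_2-t_3\omega_3)}\int\phi(t)e^{it\varpi}dt\Big)+O(K^{-1}).
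\]
Its mean square is $\ges1$, since $|\int\phi\,e^{it\varpi}|\ge\frac12\int\phi$. Hence $\E\mathcal Y_N^2\ges\sum_{1\ll K\le N/4}K^{-1-6\al}$, which diverges for $\al\le-\frac16$. By the equivalence of moments and the Paley--Zygmund inequality, the laws of $\mathcal Y_N$ are not tight.
\end{proof}

\appendix

\section{Counting estimate}\label{SEC:A}
We prove Lemma \ref{LEM:count}, a version of the two-vector counting estimates in \cite[Section 4]{Bring}. Summing first in the time frequency gives
\[
(g_K*g_M)(\ze)\les\frac1{KM}\sum_{\pm,\pm}\sum_{|n_1|\le2M}\jb{\tau\pm|n_1|\pm|n-n_1|}^{-1-\eps}.
\]
It suffices to show that $|n_1|\pm|n-n_1|$ lies in a given unit interval for $\les M^3/\min(M,\jb n)$ values of $n_1$. This is trivial for $n=0$. Otherwise, the count is bounded by the volume of the corresponding set of $y\in\R^3$, with the interval enlarged by a constant. In the coordinates $\rho=|y|$ and $\rho'=|n-y|$, the volume element is $2\pi\rho\rho'|n|^{-1}d\rho\,d\rho'$. Here $\rho\les M$ and $\rho'\les M+|n|$, and for fixed $\rho$ the variable $\rho'$ lies in an interval of bounded length. So the volume is $\les M^2(M+|n|)/|n|$, as required.

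\section{The covariance on the light cone}\label{SEC:B}
We prove Lemma \ref{LEM:cone}. Let $C(t,t',x)=\E[z(t,x)z(t',0)]$ and $C_L=(\psi_L-\psi_{2L})C$ for $L\ge1$.

\emph{Step 1: decomposition of $C_L$.} Let $f(\rho)=\rho^{-2}\varphi(\rho)^2(\psi(\rho/L)-\psi(\rho/2L))$ and
\[
F(\tau,x)=\sum_nf(|n|)\cos(\tau|n|)e^{in\cdot x}.
\]
For $0\le\rho\le2T_0$, It\^o's isometry gives
\begin{equation}\label{CL}
C_L(t,t-\rho,x)=\int_0^{2T_0}\varpi(\sigma)\big(F(\rho,x)-F(\rho+2\sigma,x)\big)d\sigma .
\end{equation}
Up to a constant, $\varpi(\sigma)=\vartheta^2\ind_{[0,T]}(t-\rho-\sigma)\chi(\sigma)\chi(\rho+\sigma)$. This weight is uniformly bounded in $L^{1/(2\eps)}$.

The odd function $h(\rho)=\rho f(|\rho|)$ is supported in $|\rho|\sim L$ and has variation $\les L^{-1+2\be}$. Hence $h(\rho)=\int_\R k(\sigma)\sin(\sigma\rho)d\sigma$, where $k$ is odd and $|k(\sigma)|\les L^{2\be}\jb{L\sigma}^{-1}$.

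Let $k_0$ be $k$ times a smooth even cutoff, supported in $[-1,1]$ and equal to $1$ at $0$. Define $h_0$, $f_0$, $F_0$, and $C_L^0$ from $k_0$ by the same formulas. Put $f_1=f-f_0$ and $C^1_L=C_L-C_L^0$. The function $h_0$ is the convolution of $h$ with a Schwartz function of integral one. Therefore
\[
|f_1(|n|)|\les\jb n^{-1}\int\jb{|n|-\rho}^{-10}d\nu(\rho),
\]
where $\nu$ is a positive measure on $[L,4L]$ of mass $\les L^{-1+2\be}$. Summing over $n$, we get, uniformly in $t$, $t'$, and $n'\in\Z^3$,
\begin{equation}\label{rem}
\|C^1_L\|_{L^2_x}\les L^{-1+2\be},\qquad\|C^1_L\|_{H^1_x}\les L^{2\be},\qquad\sum_n\frac{|f_1(|n|)|}{\jb{n+n'}}\les L^{-1+2\be}.
\end{equation}

Since $k_0$ is odd, $f_0(\rho)\cos(\tau\rho)=\int k_0(\sigma)\rho^{-1}\sin((\sigma+\tau)\rho)d\sigma$. For $|\tau|\le2$ and $|x|\le1$, no periodic image of the cone contributes, and Kirchhoff's formula gives
\[
F_0(\tau,x)=\frac{2\pi^2}{|x|}\big(k_0(|x|-\tau)+k_0(|x|+\tau)\big).
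\]
On the cone $\tau=|x|$, the first term is $k_0(0)=0$. This is the key cancellation. Applying H\"older's inequality in $\sigma$ to the second term of \eqref{CL}, we obtain
\begin{equation}\label{cone}
|C^0_L(t,t-\rho,\rho\omega)|\prec L^{2\be}\rho^{-1}\jb{L\rho}^{-1},\qquad\omega\in S^2 .
\end{equation}

\emph{Step 2: the operator $\Sigma-\gamma$.} The trace inequality $\int_{|x|=\rho}|F|^2\les\|F\|_{L^2}\|F\|_{H^1}$ holds uniformly for $\rho\le1$. Use it for $C^1_L$, use \eqref{cone} for $C_L^0$, and sum over dyadic $L$. The part $(1-\psi_1)C$ is bounded. We find
\[
\sup_t\int_{S^2}C(t,t-\rho,\rho\omega)^2d\omega\les\rho^{-2-4\be-C\eps}.
\]
By Wick's formula and \eqref{G},
\[
(\Sigma-\gamma)b(t,x)=2\int_0^\infty\chi(\rho)\rho\int_{S^2}C(t,t-\rho,\rho\omega)^2\big(b(t-\rho,x-\rho\omega)-b(t,x)\big)d\omega\,d\rho .
\]
Take the Fourier transform in $x$ and use Minkowski's inequality. With $\lambda=4\be+2C\eps$, this gives
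\[
\|(\Sigma-\gamma)b\|_{L^2}\les\int_0^1\rho^{-1-4\be-C\eps+\lambda}d\rho\ \|b\|_{H^\lambda(\T^4)}.
\]
The claim follows, since $\|P_Mb\|_{H^\lambda(\T^4)}\les M^{\lambda-1/2}\|b\|_X$ and $\|P_Mf\|_Y\les M^{-1/2}\|f\|_{L^2}$.

\emph{Step 3: the operator $\Pi_R$.} This operator preserves spatial frequencies, so we fix the frequency $n'$ of the input. First let $|n'|\le R/2$.

Let $\widetilde\Pi_R$ be the operator whose kernel is that of $\G$ multiplied by $\psi_RC=\sum_{L\in2^{\mathbb N_0}R}C_L$. By \eqref{G} and \eqref{cone}, the term $C_L^0$ contributes a norm $\prec\int_0^1L^{2\be}\jb{L\rho}^{-1}d\rho\prec L^{-1+2\be}$. The term $C_L^1$ obeys the same bound, by the last inequality in \eqref{rem}. Hence $\|\widetilde\Pi_R\|\prec R^{-1+2\be}$.

The difference $\Pi_R-\widetilde\Pi_R$ is obtained from $\Pi_R$ by replacing $\psi_R$ with the multiplier $\psi(|n|/R)-\psi(|n-n'|/R)$. This multiplier is $O(|n'|/R)$ and is supported in $|n|\sim R$. By Cauchy--Schwarz and \eqref{C1}, the difference has norm
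\[
\prec\frac{|n'|}R\cdot\frac{R^{2\be}}{\jb{n'}}\le R^{-1+2\be}.
\]

If $|n'|>R/2$, the case just treated applies to $\Pi_{4|n'|}$. By Cauchy--Schwarz and \eqref{C1}, the operator $\Pi_R-\Pi_{4|n'|}$ has norm $\prec\sum_{K\les|n'|}K|n'|^{-2+2\be}\les|n'|^{-1+2\be}$. This completes the proof. \qed

\end{document}
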